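# Logarithmic Duffy elements, low-order-refined preconditioning, and the optimal complexity of de Rham problems on polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, the cost of solving boundary value problems with piecewise analytic data on a Lipschitz polytope in $\mathbb R^d$. The result applies to well-posed variational problems on the spaces of the $L^2$ de Rham complex, including diffusion, elasticity, Stokes, and time-harmonic Maxwell problems with discontinuous coefficients. The solution can be computed with error $2^{-b}$ in the energy norm in $b^{d+1}(\log b)^{O(1)}$ expected bit operations, and order $b^{d+1}$ bits are needed just to write it down. Corner and edge singularities therefore cost at most logarithmic factors. The trial functions are weighted polynomials in the logarithms of the Duffy coordinates, and the test functions are of lowest order on a refined mesh. We prove that the resulting least-squares operator is spectrally equivalent to a block-diagonal mass matrix, uniformly in the degree and in the depth of refinement.

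## 1. Introduction

The subject of this paper is the cost of high-order methods on domains with corners and edges. Low-order-refined preconditioning, which goes back to Orszag [20], keeps the cost of an iteration close to the number of unknowns by replacing a high-order matrix with a sparse, spectrally equivalent one. It is well understood on tensor-product elements [5], for the whole de Rham complex [23]. Chalmers and Warburton [6] treated triangles by enlarging the low-order space. Pazner [22] instead used the Duffy transformation to build a de Rham complex on triangles, and proved degree-independent equivalence of its stiffness matrices. Three-dimensional geometries are considered in [15], and solvers of nearly linear cost on rectangles in [17].

These results concern the cost per unknown. On a polytope, the number of unknowns is dictated by the singularities. To reach the error $2^{-b}$, the $hp$ method on geometric meshes uses $O(b^3)$ unknowns in a polygon [9] and $O(b^5)$ in a polyhedron [24]; the regularity theory behind these rates can be found in [7]. A solution that is analytic up to the boundary needs only $O(b^2)$ and $O(b^3)$ unknowns, respectively. Logarithmic coordinates have been combined with geometric meshes in least-squares spectral element methods [13]. For planar problems, Nakatsukasa and Trefethen [19] obtained nearly exponential convergence from rational functions of a logarithm.

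We use the collapse in the Duffy transformation to resolve the singularities. On a simplex of the barycentric subdivision, this transformation is a composition of dilations about a vertex, an edge midpoint, and so on. In the logarithms of the dilation factors, the radius of analyticity of the solution grows linearly with the depth. Hence $O(\log b)$ elements per direction suffice, in place of $O(b)$ geometric layers. On such long elements the Jacobian weights vary by factors $2^{cb}$ and differ between the components of a differential form, so the usual nodal equivalences do not apply. We avoid this difficulty by measuring the solution and its exterior derivative in $L^2$, and by using the low-order-refined space as the *test* space.

The main result, Theorem 1, is that error $2^{-b}$ can be reached in $b^{d+1}(\log b)^{O(1)}$ expected bit operations, and that the exponent $d+1$ is optimal. In three dimensions the entire computation, including setup and multiple-precision arithmetic, thus takes asymptotically fewer bit operations than the $hp$ method has unknowns. No singular exponents are needed, and the problem may be indefinite. The two main technical steps are a uniform high-order–low-order equivalence (Theorem 2) and a regularity estimate in logarithmic Duffy coordinates (Theorem 4).

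Several tools are borrowed. Least-squares formulations with $L^2$ trial functions and $H^1$ test functions are due to Bramble, Kolev, and Pasciak [3, 4]. The regularity proof adapts complex dilation and distortion from the theory of Schrödinger operators [1, 12]. Graph solvers were applied to finite elements in [2], and our recursion on the precision is a form of Kiełbasiński's binary cascade refinement [16].

Section 2 states the main theorem and constructs the spaces. Spectral equivalence is proved in Section 3, and regularity and approximation in Section 4. Section 5 contains the algorithm and the lower bound, and Section 6 concludes.

**Remark 1 (Notation).** We write $x\lesssim y$ if $x\le Cy$, and $x\approx y$ if also $y\lesssim x$. Constants may depend on the fixed mesh, on the function spaces, and on the parameters of Definition 1. They do not depend on the accuracy $b$, the degree $N$, or the depth $L$. The symbol $\tilde O$ hides powers of $\log b$. The $H^k(D)$ norm is $\|\cdot\|_{k,D}$, and $(\cdot,\cdot)$ is the bilinear $L^2$ pairing. Polynomials of degree at most $N$ in each variable form the space $\mathcal Q_N$. Bit operations are counted on a random access machine.

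## 2. Finite element spaces

### 2.1. Problems on the de Rham complex

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz polytope with a fixed simplicial mesh $\mathcal T$ whose vertices are rational. Let $\Gamma\subseteq\partial\Omega$ be a union of mesh facets, with complementary part $\Gamma'$. Either part may be empty, and otherwise their interface is assumed to be Lipschitz. The de Rham complex is
$$H_\Gamma\Lambda^0\xrightarrow{\ \mathrm d\ }H_\Gamma\Lambda^1\xrightarrow{\ \mathrm d\ }\cdots\xrightarrow{\ \mathrm d\ }H_\Gamma\Lambda^d ,$$
where $H_\Gamma\Lambda^k$ consists of the $k$-forms $v$ with $v,\mathrm dv\in L^2$ and zero tangential trace on $\Gamma$. For $d=3$ these spaces are $H^1$, $H(\mathrm{curl})$, $H(\mathrm{div})$, and $L^2$.

Let $\mathcal H$ be a finite product of such spaces, each factor having its own $k$ and $\Gamma$, and put $\mathcal Ev=(v,\mathrm dv)$. Given a real matrix field $A$ and a real vector field $f$, we seek $u\in\mathcal H$ such that
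$$(A\,\mathcal Eu,\mathcal Ev)=(f,\mathcal Ev)\qquad\text{for all }v\in\mathcal H. \tag{1}$$
The quantity to be computed is $U=\mathcal Eu$.

**Definition 1.** Fix $R,M>0$. The data $(A,f)$ are *admissible* if:

- on each $T\in\mathcal T$, their entries extend holomorphically to the complex $R$-neighborhood of $T$ and are bounded there by $M$;
- the operator $\mathcal H\to\mathcal H'$ in (1) has an inverse of norm at most $M$.

A *$b$-bit input* consists of polynomials that approximate the entries within $2^{-2b}$ on each $T$. They have degree $O(b)$ and dyadic monomial coefficients of $O(b)$ bits.

Such inputs exist by the Bernstein–Walsh theorem, and their length is $O(b^{d+1})$. Problem (1) includes second-order elliptic systems, the Helmholtz, Maxwell, and Stokes equations, and mixed Hodge Laplace problems, whenever they are well posed. Images of $\Omega$ under piecewise analytic bi-Lipschitz maps are covered by pullback.

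**Theorem 1.** *The following hold for all sufficiently large $b$.*

*(i) There is a randomized algorithm which, given a $b$-bit input for admissible data, returns a function $W$ with $\|U-W\|_0\le2^{-b}$. It is represented by $O(b^d\log^{d-1}b)$ coefficients in the space $X_N$ of Definition 2. The output is always correct, and the expected cost is $\tilde O(b^{d+1})$ bit operations.*

*(ii) Fix any admissible $A$. Suppose that a set $\mathcal S\subset L^2$ contains a function within $2^{-b}$ of $U$ for every admissible $f$. Then $\log\#\mathcal S\gtrsim b^{d+1}$ and $\dim\operatorname{span}\mathcal S\gtrsim b^d$.*

By (ii), every algorithm needs order $b^{d+1}$ bit operations in the worst case, whatever output format it uses.

We use two known results. Here $H^1_\Gamma$ means that all components lie in $H^1$ and vanish on $\Gamma$.

- **(R1)** [21] Every $v\in H_\Gamma\Lambda^k$ can be written as $v_1+\mathrm dv_2$, with $v_1,v_2\in H^1_\Gamma$ and $\|v_1\|_1+\|v_2\|_1\lesssim\|\mathcal Ev\|_0$. The same holds for the domain of the adjoint $\delta$ of $\mathrm d$, with $\delta,\Gamma'$ in place of $\mathrm d,\Gamma$.
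- **(R2)** [8, 10] For some $r>2$, the operator $1-\Delta:W^{1,r}_\Gamma\to W^{-1,r}_\Gamma$ is an isomorphism, and likewise for $\Gamma'$.

The first of these reduces (1) to a problem with test functions in $H^1$. Write $\mathcal D\phi=(\phi,\nabla\phi)$.

**Lemma 1.** *There are a finite product $V$ of scalar spaces $H^1_\Gamma$ and $H^1_{\Gamma'}$, and fields $\mathcal A,g$ that are fixed affine functions of $A,f$, such that*
$$B(U,\phi):=(\mathcal AU,\mathcal D\phi)=(g,\mathcal D\phi)\qquad\text{for all }\phi\in V, \tag{2}$$
$$\|W\|_0\approx\sup_{\phi\in V}\frac{B(W,\phi)}{\|\phi\|_1}\qquad\text{for all }W\in L^2. \tag{3}$$

*Proof.* For each factor of $\mathcal H$, take forms $v_1,v_2\in H^1_\Gamma$ and $\tau_1,\tau_2\in H^1_{\Gamma'}$ of degrees $k,k-1,k+1,k+2$. Let $\phi$ collect their components, and set
$$B(W,\phi)=\big(AW,(v_1+\mathrm dv_2,\mathrm dv_1)\big)+\big(W,(-\delta\tau_1,\tau_1+\delta\tau_2)\big).$$
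Then (2) holds with right-hand side $(f,(v_1+\mathrm dv_2,\mathrm dv_1))$.

Split $W=\mathcal Ew+W^\perp$ orthogonally, with $w\in\mathcal H$. The orthogonal complement of the graph of $\mathrm d$ consists of the pairs $(-\delta\tau,\tau)$. By (R1), testing with $\tau_1,\tau_2$ alone bounds $\|W^\perp\|_0$ by the supremum in (3). By (R1) and well-posedness, testing with $v_1,v_2$ alone bounds $\|\mathcal Ew\|_0$ by that supremum plus $\|W^\perp\|_0$. The reverse inequality is clear. ∎

### 2.2. Logarithmic Duffy transformation

A simplex $\kappa$ of the barycentric subdivision of $\mathcal T$ corresponds to a flag of mesh faces $F_0\subset\dots\subset F_d$ with $\dim F_j=j$. Its vertices are the barycenters $a_j$ of the $F_j$. Let $H_j^s(y)=a_j+s(y-a_j)$.

For $t\in Q=[0,\infty)^{d-1}\times[0,1]$, put $s_j=e^{-t_j}$ for $j<d$, and $s_d=t_d$. Put $\rho_j=s_1\cdots s_j$ and $\rho_0=1$. We define
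$$\varphi_\kappa(t)=a_0+\sum_{j=1}^d\rho_j(a_j-a_{j-1})=H_0^{s_1}\circ\dots\circ H_{d-1}^{s_d}(a_d). \tag{4}$$
As a function of $s$, this is the usual Duffy transformation. We also write
$$|t|=\sum_{j<d}t_j,\qquad \rho=\rho_{d-1}=e^{-|t|},\qquad \mu=\exp\Big(\tfrac12\sum_{j<d}(d-1-j)t_j\Big).$$
The volume element is then $dx=c_\kappa\mu^{-2}\rho^2\,dt$, with a constant $c_\kappa$.

Trial functions $W$ and test functions $\phi$ are represented on $Q$ by functions $q_\kappa$ and $p_\kappa$, where
$$W\circ\varphi_\kappa=\mu\rho^{-1}q_\kappa,\qquad \phi\circ\varphi_\kappa=\mu\,p_\kappa. \tag{5}$$
Thus $\|W\|_{0,\kappa}^2=c_\kappa\|q_\kappa\|_{0,Q}^2$. To express the $H^1$ norm, introduce the weights
$$w_0=e^{-t_{d-1}},\qquad w_i=\rho/\rho_i\quad(1\le i\le d-1),\qquad w_d=1.$$
With the convention $\partial_0p=p$, define $|||p|||^2=\sum_{i=0}^d\|w_i\partial_ip\|_{0,Q}^2$. Let $Q_L=[0,L]^{d-1}\times[0,1]$.

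**Proposition 1.** *There are matrices $Z_i$, polynomial in $s$, such that*
$$(\mathcal D\phi)\circ\varphi_\kappa=\mu\rho^{-1}\sum_{i=0}^dZ_i\,w_i\partial_ip_\kappa. \tag{6}$$
*Moreover, for $L\ge1$,*
$$\|\phi\|_{1,\kappa}\approx|||p_\kappa|||,\qquad \|p_\kappa\|_{0,Q_L}\lesssim L\,|||p_\kappa|||. \tag{7}$$

*Proof.* The $\rho_j$ are affine coordinates on $\kappa$. We have $\partial_i=-\sum_{j\ge i}\rho_j\partial_{\rho_j}$ for $1\le i<d$, and $\partial_d=\rho\,\partial_{\rho_d}$. Consequently
$$\rho\,\partial_{\rho_j}=w_j(\partial_{j+1}-\partial_j)\quad(1\le j\le d-2),\qquad \rho\,\partial_{\rho_{d-1}}=-\partial_{d-1}-t_d\partial_d .$$
The factor $\mu$ does not depend on $t_{d-1}$ or $t_d$. The ratio $\rho/w_0$ is a monomial in $s$, as are $w_j/w_{j+1}$ and $w_j/w_0$ for $1\le j\le d-2$. This proves (6), and hence $\|\phi\|_{1,\kappa}\lesssim|||p_\kappa|||$.

Conversely, the formulas for $\partial_i$ give $\|w_i\mu^{-1}\partial_i(\mu p_\kappa)\|_{0,Q}\lesssim\|\nabla\phi\|_{0,\kappa}$ for $i\ge1$. It remains to bound $\|w_0p_\kappa\|_{0,Q}\approx\|\phi/\rho_{d-2}\|_{0,\kappa}$. For $m\ge1$, Hardy's inequality gives
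$$\int_0^\infty e^{-mt}y^2\lesssim\int_0^\infty e^{-mt}(y')^2+\int_0^1y^2.$$
Applying it in $t_i$ with $m=d-1-i$, we obtain
$$\|\phi/\rho_i\|_{0,\kappa}\lesssim\|\nabla\phi\|_{0,\kappa}+\|\phi/\rho_{i-1}\|_{0,\kappa},\qquad 1\le i\le d-2.$$
Induction proves the equivalence in (7). The second estimate follows from $\int_0^Ly^2\lesssim L\int_0^1y^2+L^2\int_0^L(y')^2$, applied in $t_{d-1}$. ∎

We next describe how the simplices fit together. Label the facets of $Q$ as follows: facet $k$ is $\{t_k=0\}$ for $k<d$, facet $d$ is $\{t_d=1\}$, and facet $d+1$ is $\{t_d=0\}$. Facet $k$ is mapped to the facet of $\kappa$ opposite $a_{k-1}$. The neighbor across it has the flag that differs only in $F_{k-1}$, and the two maps (4) agree there.

For one scalar component of $V$, regard $p=(p_\kappa)$ as a vector indexed by $\kappa$. Let $J_k$ exchange the entries of neighbors across facet $k$. If $F_{d-1}\subset\partial\Omega$, let $J_{d+1}$ multiply the entry by $-1$ if the component is required to vanish there, and by $1$ otherwise. The conditions for conformity are
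$$p=J_kp\quad\text{on facet }k,\qquad 1\le k\le d+1. \tag{8}$$
The $J_k$ are orthogonal involutions. They commute when $|k-l|\ge2$, because the possible choices of one member of a flag depend only on the two adjacent members.

### 2.3. Construction of spaces

Let $L$, $N\ge L$, and $K\ge4$ be powers of two. Partition each of the first $d-1$ coordinates at the *breakpoints* $0,1,2,4,8,\dots$, and leave $[0,1]$ undivided in the last coordinate. The resulting boxes are the *cells*. Subdividing every interval at its $KN+1$ Chebyshev–Lobatto points gives the *refined grid*.

**Definition 2.** The high-order space $X_N$ consists of the $W\in L^2$ for which every $q_\kappa$ has components in $\mathcal Q_{N-1}$ on each cell of $Q_L$ and vanishes outside $Q_L$. The low-order-refined space $V_0$ consists of the $\phi\in V$ for which every $p_\kappa$ is piecewise multilinear on the refined grid and vanishes outside $Q_{2L}$.

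The degrees of freedom are the Chebyshev coefficients of the $q_\kappa$ and the nodal values of the $p_\kappa$, the latter subject to (8). The factor $K$ will be a fixed constant, so
$$n:=\dim X_N+\dim V_0\approx N^d(1+\log L)^{d-1}.$$

Call a function *cellwise analytic with bound $M'$* if, after each cell is mapped to $[-1,1]^d$, it extends holomorphically to a fixed complex neighborhood and is bounded there by $M'$. Its Chebyshev interpolant in $\mathcal Q_{N-1}$ then has uniform error $\lesssim M'e^{-cN}$.

By (5) and (6),
$$B(W,\phi)=\sum_\kappa\sum_{i=0}^d(w_iA_iq_\kappa,\partial_ip_\kappa)_Q,\qquad (g,\mathcal D\phi)=\sum_\kappa\sum_{i=0}^d(w_ig_i,\partial_ip_\kappa)_Q, \tag{9}$$
where $A_i=c_\kappa Z_i^T(\mathcal A\circ\varphi_\kappa)$ and $g_i=c_\kappa\mu^{-1}\rho\, Z_i^T(g\circ\varphi_\kappa)$. If $t\ge0$ and $|\sigma|\le\epsilon(1+t)$ with $\epsilon$ small, then $|e^{-t-\sigma}-e^{-t}|\lesssim\epsilon$. Therefore $w_i$, $A_i$, and $g_i$ are cellwise analytic with bound $O(1)$. In particular, $A_i$ and $\nabla A_i$ are bounded on $Q$.

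## 3. Low-order-refined preconditioning

### 3.1. Spectral equivalence

Let $\mathbf M$ be the mass matrix of $X_N$, and let $\mathbf B$ be the matrix of $B$ on $X_N\times V_0$, with rows indexed by test functions. For a node $\nu$ of the refined grid on $Q_{2L}$, let $\omega_\nu$ be the union of the adjacent grid boxes. With $\bar w_i=\max(w_i,N^{-3})$, define $\mathbf G$ on $V_0$ by
$$\mathbf p^T\mathbf G\mathbf p=\sum_\kappa\Big[\sum_\nu|\omega_\nu|\,\bar w_0(\nu)^2|p_\kappa(\nu)|^2+\sum_{i=1}^d\sum_{\nu\nu'}|\omega_\nu|\,\bar w_i(\nu)^2\frac{|p_\kappa(\nu)-p_\kappa(\nu')|^2}{|\nu-\nu'|^2}\Big]. \tag{10}$$
The last sum runs over the grid edges in direction $i$, and each coefficient is rounded to a power of two within a factor of two. The matrix $\mathbf G$ is symmetric and diagonally dominant, with $O(n)$ nonzero entries.

**Theorem 2.** *There is a constant $K$ such that, for all $N\ge L$ and all vectors $\mathbf x$,*
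$$\mathbf x^T\mathbf B^T\mathbf G^{-1}\mathbf B\,\mathbf x\approx\mathbf x^T\mathbf M\mathbf x .$$

The proof constructs an approximate Fortin operator from one-dimensional pieces. Until $K$ is fixed, all constants are independent of $K$.

Let $\psi_\nu$ be the hat functions of the refined grid on $[0,2L]$ or on $[0,1]$, and define
$$\pi y=\sum_\nu\frac{(y,\psi_\nu)}{(1,\psi_\nu)}\,\psi_\nu .$$
Let $\Sigma$ be the union of the two grid intervals on each side of every breakpoint, including the endpoints.

**Lemma 2.** *There is an operator $\tilde\pi$ with $(\pi y)'=\tilde\pi y'$. Let $w=1$ or $w=e^{-t}$. Then $\pi$, $\tilde\pi$, and their adjoints are bounded in the norms $\|w^{\pm1}\cdot\|_0$. Suppose that $q$ is a polynomial of degree less than $N$ between breakpoints, and that $y=w\alpha q$ with $|\alpha|+|\alpha'|\lesssim1$. Then*
$$\|q\|_{0,\Sigma}+\|w^{-1}(y-\pi^*y)\|_0+\|w^{-1}(y-\tilde\pi^*y)\|_0\lesssim K^{-1}\|q\|_0. \tag{11}$$

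*Proof.* Adjacent grid intervals have comparable lengths $h_\nu$, and $h_\nu\lesssim L/(KN)\le1/K$. Put $\Psi_\nu(t)=\int_0^t\psi_\nu/(1,\psi_\nu)$. Integration by parts shows that, between the nodes $\nu$ and $\nu+1$,
$$(\pi y)'=h_\nu^{-1}(y',\Psi_\nu-\Psi_{\nu+1}).$$
This defines $\tilde\pi$. The kernels of $\pi$ and $\tilde\pi$ have size $O(h_\nu^{-1})$ and couple only adjacent intervals, which gives boundedness. Moreover $\pi^*1=1$, and $\tilde\pi^*1=\sum_\nu(\Psi_\nu-\Psi_{\nu+1})$ equals $1$ except on the two end intervals.

We use Poincaré's inequality on the intervals that do not touch a breakpoint, and local boundedness on the others. The last two terms in (11) are then bounded by a constant times
$$\|hq\|_0+\|hq'\|_0+\|q\|_{0,\Sigma},$$
where $h$ is the local grid size and $q'$ is taken piecewise. The first term is $\lesssim K^{-1}\|q\|_0$.

For the other two, map an interval between breakpoints to $[-1,1]$. There $h\lesssim(KN)^{-1}\sqrt{1-x^2}+(KN)^{-2}$ and $|\Sigma|\lesssim(KN)^{-2}$. The claim follows from the classical inequalities
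$$\|\sqrt{1-x^2}\,q'\|_0\lesssim N\|q\|_0,\qquad\|q'\|_0\lesssim N^2\|q\|_0,\qquad\|q\|_{L^\infty}\lesssim N\|q\|_0.\qquad∎$$

### 3.2. Proof of Theorem 2

Given $\phi\in V$, we construct $\phi_0\in V_0$ such that
$$\|\phi_0\|_1\lesssim\|\phi\|_1,\qquad|B(W,\phi-\phi_0)|\lesssim K^{-1}\|W\|_0\|\phi\|_1\quad\text{for all }W\in X_N. \tag{12}$$
Each component is treated separately. Norms of $p=(p_\kappa)$ include the sum over $\kappa$.

*Step 1: truncation.* Multiply $p$ by $\prod_{j<d}\chi(t_j)$, where $\chi=1$ on $[0,L]$, $\chi=0$ beyond $3L/2$, and $|\chi'|\le2/L$. This preserves (8) and $B(W,\phi)$. By the second estimate in (7), it increases $|||p|||$ by at most a constant factor. We again call the result $p$.

*Step 2: quasi-interpolation.* Let $\hat p=(\pi\otimes\dots\otimes\pi)p$. It vanishes when $t_j=2L$ for some $j<d$. We have $\partial_i\hat p=\Pi_i\partial_ip$, where $\Pi_i$ is the tensor product with $\tilde\pi$ in direction $i$ and $\pi$ in the others. Since $w_i$ is a product of the weights in Lemma 2, $|||\hat p|||\lesssim|||p|||$.

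For $y=w_iA_iq_\kappa$, write $I-\Pi_i^*$ as a telescoping sum over the directions and apply (11). This gives
$$|(y,\partial_i(p_\kappa-\hat p_\kappa))_Q|=|(y-\Pi_i^*y,\partial_ip_\kappa)_Q|\lesssim K^{-1}\|q_\kappa\|_{0,Q}\,\|w_i\partial_ip_\kappa\|_{0,Q}. \tag{13}$$

*Step 3: conformity.* For a set $S$ of facet labels, let $P_S$ be the orthogonal projection onto the vectors fixed by all $J_k$, $k\in S$. Let $S(\nu)$ be the set of facets containing the node $\nu$, and set $p_0(\nu)=P_{S(\nu)}\hat p(\nu)$. The multilinear function $p_0$ satisfies (8), so it defines $\phi_0\in V_0$.

For multilinear functions, $|||\cdot|||^2$ is equivalent to the sum (10) with $w_i$ in place of $\bar w_i$. The projections do not increase the nodal terms of this sum, nor the terms of edges with $S(\nu)=S(\nu')$.

Any other edge, say in direction $i$, has $S(\nu)=S$ and $S(\nu')=S'=S\setminus\{j\}$, where facet $j$ is normal to the edge. Its length is the first grid size $h_*$ on $[0,1]$, which is the same for all facets. Let $I_j$ be the maximal run of consecutive integers in $S$ that contains $j$. The commutation of the $J_k$ gives $P_S=P_{S'}P_{I_j}$, and so
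$$p_0(\nu)-p_0(\nu')=P_{S'}\big[\hat p(\nu)-\hat p(\nu')-(I-P_{I_j})\hat p(\nu)\big].$$
We have $|(I-P_{I_j})v|\lesssim\sum_{k\in I_j}|(I-J_k)v|$, because both sides are seminorms with the same kernel on a fixed finite-dimensional space.

The vector $(I-J_k)\hat p(\nu)$ is a weighted mean over $\omega_\nu$ of $(I-J_k)p$, which vanishes on facet $k$. With $k^*=\min(k,d)$, Friedrichs' inequality in the normal direction gives
$$|\omega_\nu|\,h_*^{-2}\,|(I-J_k)\hat p(\nu)|^2\lesssim\|\partial_{k^*}p\|^2_{0,\omega_\nu}.$$
The weights also match: $w_{k^*}(\nu)=w_i(\nu)$ for every $k\in I_j$. Indeed, $w_{d-1}=w_d=1$, and for $1\le k\le d-2$ we have $w_k=e^{-t_{k+1}}w_{k+1}$, with $t_{k+1}=0$ at $\nu$ whenever $k+1\in I_j$. Summing over the edges yields $|||p_0|||\lesssim|||p|||$.

The difference $p_0-\hat p$ is supported in grid boxes that touch a facet. By (11), the norm of $q_\kappa$ on these boxes is $\lesssim K^{-1}\|q_\kappa\|_{0,Q}$. Together with (7), (9), and (13), this proves (12).

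*Step 4: conclusion.* Fix $K$ large. Then (3) and (12) give
$$\|W\|_0\approx\sup_{\phi_0\in V_0}\frac{B(W,\phi_0)}{\|\phi_0\|_1}\qquad\text{for all }W\in X_N.$$
Replacing $w_i$ by $\bar w_i$ increases the discrete norm squared by at most
$$CN^{-6}h_*^{-2}\|p_0\|_{0,Q_{2L}}^2\lesssim N^{-2}L^2|||p_0|||^2\le|||p_0|||^2 .$$
Hence $\mathbf G$ is spectrally equivalent to the $H^1$ Gram matrix of $V_0$, and the theorem follows. ∎

## 4. Regularity and approximation

**Theorem 3.** *There are constants $\beta>0$ and $C_0\ge1$ such that, for $N\ge C_0L$,*
$$\inf_{W\in X_N}\|U-W\|_0\lesssim e^{-\beta L}.$$

For $N\approx L$, this is the rate $\exp(-c\,n^{1/d}/(\log n)^{1-1/d})$. It rests on the following estimate.

**Theorem 4.** *The function $U\circ\varphi_\kappa$ is analytic in the interior of $Q$, and for every multi-index $\alpha$,*
$$|\partial^\alpha(U\circ\varphi_\kappa)(t)|\le e^{C(1+|t|)}\,C^{|\alpha|}\,\alpha!\prod_{j=1}^d(1+t_j)^{-\alpha_j}.$$

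*Proof of Theorem 3.* The side of a cell in direction $j$ has length at most $1+t_j$, for every point $t$ of the cell. By Theorem 4, $\mu^{-1}\rho\,U\circ\varphi_\kappa$ is therefore cellwise analytic on $Q_L$ with bound $e^{CL}$. Its interpolation error in $L^2(Q_L)$ is $\lesssim e^{CL-cN}$, which is at most $e^{-L}$ if $C_0$ is large.

The rest of $\kappa$ has volume $\lesssim e^{-2L}$. By Hölder's inequality, it suffices to show that $\|U\|_{L^{r'}}\lesssim1$ for some $r'>2$.

Let $\mathcal P$ be the $L^2$-orthogonal projection onto $\mathcal DV$. It is bounded on $L^r$ by (R2). Equation (2) says that $\mathcal P\mathcal AU=\mathcal Pg$, and (3) says that $\mathcal A^T\mathcal P\mathcal A$ is uniformly positive definite on $L^2$. For small fixed $\theta>0$, the operator $I-\theta\mathcal A^T\mathcal P\mathcal A$ is thus a strict contraction on $L^2$ and is bounded on $L^r$. By the Riesz–Thorin theorem it is a strict contraction on $L^{r'}$ for some $r'>2$. The bound follows from
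$$U=\theta\sum_{k\ge0}(I-\theta\mathcal A^T\mathcal P\mathcal A)^k\mathcal A^T\mathcal Pg.\qquad∎$$

The rest of this section proves Theorem 4. We deform $\Omega$ by a complex map that changes the dilation factors in (4) and is almost conformal.

### 4.1. Complex dilation

Fix $\kappa$ and $t$. For $0\le j\le d-1$, let $D_j^t=H_0^{s_1}\circ\dots\circ H_{j-1}^{s_j}$, with $D_0^t$ the identity. This affine map has gradient $\rho_jI$ and depends holomorphically on $t$. Put $D^t=D^t_{d-1}$ and $x_j=D^t_ja_j$.

Let $\lambda_v$ be the hat functions of $\mathcal T$, and define
$$\eta_j=\min_{v\in F_j}\lambda_v,\qquad G_j=1-(j+1)\eta_j,$$
where the minimum is over the vertices of $F_j$. The set $\{\eta_j>0\}$ is the open star of $F_j$ in $\overline\Omega$. On this set,
$$G_j(y)\approx|y-a_j|,\qquad G_j(H_j^sy)=sG_j(y)\quad(0<s\le1).$$
The map $D_j^t$ takes this star onto a relatively open subset of $\overline\Omega$, and it keeps each point in the relative interior of the same mesh face.

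With $c_j=(j+1)/(d+2)^2$, define
$$O_j=\{\eta_j\ge c_{j+1}\}=\{G_j\le\theta_j\},\qquad O_j'=\{\eta_j\ge c_j\}=\{G_j\le\theta_j'\}.$$
Here $0<\theta_j<\theta_j'<1$, and $O'_{j+1}\subset O_j$. The set $O_{d-1}$ is a neighborhood in $\overline\Omega$ of the segment $[a_{d-1},a_d]$, on which $\eta_{d-1}\ge1/(d+1)$.

Let $\mathcal Z$ be the set of $\zeta=(\sigma,z)$ such that $\sigma\in\mathbb C^{d-1}$ satisfies $|\sigma_j|<\epsilon(1+t_j)$, and $z$ is a complex vector parallel to $F_{d-1}$ with $|z|<\epsilon$.

**Lemma 3.** *For $\epsilon$ small, independently of $t$, there is a holomorphic map $\zeta\mapsto Y_\zeta$ from $\mathcal Z$ to $L^2(O_{d-1})$ with $\|Y_\zeta\|_0\le M_t:=e^{C(1+|t|)}$. For all sufficiently small real $\zeta$, it satisfies $Y_\zeta(y)=U(D^{t+\sigma}(y+z))$.*

*Proof.* *Step 1: cutoffs.* For $1\le j\le d$, put $\ell_j=t_j+\log(\theta'_{j-1}/\theta_{j-1})$, omitting $t_j$ when $j=d$. At $x=D^t_{j-1}y$ with $y\in O'_{j-1}$, set
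$$\chi_j(x)=\min\big\{1,\ \ell_j^{-1}\log\big(\theta'_{j-1}/G_{j-1}(y)\big)\big\},$$
and set $\chi_j=0$ elsewhere. These functions are Lipschitz. For $j<d$, we have $\chi_j=1$ on $D_j^tO_{j-1}$, which contains the support of $\chi_{j+1}$. Also $\chi_d=1$ on $D^tO_{d-1}$. Since $\rho_{j-1}G_{j-1}(y)\approx|x-x_{j-1}|$,
$$\ell_j|\nabla\chi_j|\lesssim|x-x_{j-1}|^{-1},\qquad \ell_j\chi_j\lesssim1+\big|\log|x-x_{j-1}|\big| . \tag{14}$$

Let $\gamma=\sum_{j<d}\sigma_j\chi_j$ and $\xi(x)=\min_j|x-x_j|$. Because $|\sigma_j|\lesssim\epsilon\ell_j$, for small $\epsilon$ we obtain
$$|\nabla\gamma|\lesssim\epsilon\,\xi^{-1},\qquad|e^{-\gamma}-1|\lesssim\epsilon\,\xi^{-1/4}. \tag{15}$$

*Step 2: the deformation.* Set $\Phi(x)=x$ outside the support of $\chi_1$. Otherwise, let $j$ be the largest index with $x\in\operatorname{supp}\chi_j$, write $x=D^t_{j-1}y$, and set
$$\Phi(x)=\begin{cases}D_{j-1}^{t+\sigma}\big(a_{j-1}+e^{-\sigma_j\chi_j(x)}(y-a_{j-1})\big),&j<d,\\[2pt] D^{t+\sigma}\big(y+\chi_d(x)z\big),&j=d.\end{cases}$$
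The formulas for $j-1$ and $j$ agree where $\chi_{j-1}=1$ and $\chi_j=0$, so $\Phi$ is Lipschitz. Differentiation gives $\nabla\Phi=e^{-\gamma}\Theta$, where in the two cases
$$\Theta=I-\sigma_j(x-x_{j-1})\otimes\nabla\chi_j,\qquad \Theta=I+\rho\,z\otimes\nabla\chi_d .$$
By (14) and $|\nabla\chi_d|\lesssim\rho^{-1}$, we have $|\Theta-I|\lesssim\epsilon$. Thus $|\nabla\Phi-I|\lesssim\epsilon\,\xi^{-1/4}$. Integrate this within a simplex, along the segment from $x$ to a vertex other than $F_0$, which $\Phi$ fixes. The result is
$$|\Phi(x)-x|\lesssim\epsilon. \tag{16}$$
Hence $\mathcal A\circ\Phi$ and $g\circ\Phi$ are defined on each simplex through its holomorphic extensions, and $|\mathcal A\circ\Phi-\mathcal A|\lesssim\epsilon$.

For real $\zeta$, the displacement $\Phi(x)-x$ is parallel to every mesh face that contains $x$. For fixed $t$, its Lipschitz constant tends to zero with $\zeta$. For small real $\zeta$, therefore, $\Phi$ is a bi-Lipschitz map of $\overline\Omega$ that takes every mesh face onto itself. In particular, composition with $\Phi$ preserves $V$.

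*Step 3: the deformed problem.* On the complexified spaces, define
$$\mathcal D_\zeta\phi=\det\Theta\,\big(e^{-\gamma}\phi,\ \Theta^{-T}(\nabla\phi+(d-2)\phi\nabla\gamma)\big),$$
$$B_\zeta(W,\phi)=\big((\mathcal A\circ\Phi)W,\mathcal D_\zeta\phi\big),\qquad g_\zeta(\phi)=\big(e^{-\gamma}g\circ\Phi,\mathcal D_\zeta\phi\big).$$
For small real $\zeta$, test (2) with $(e^{(d-2)\gamma}\phi)\circ\Phi^{-1}$ and change variables. This gives
$$B_\zeta(e^{-\gamma}U\circ\Phi,\phi)=g_\zeta(\phi)\qquad\text{for all }\phi\in V. \tag{17}$$

Sobolev's inequality gives $\|\xi^{-1/4}\phi\|_0\lesssim\|\phi\|_1$. For $d\ge3$, Hardy's inequality gives $\|\xi^{-1}\phi\|_0\lesssim\|\phi\|_1$, while for $d=2$ the term containing $\nabla\gamma$ is absent. By (15), $\|\mathcal D_\zeta\phi-\mathcal D\phi\|_0\lesssim\epsilon\|\phi\|_1$. Regarding $B$ and $B_\zeta$ as operators $L^2\to V'$, we obtain
$$\|B_\zeta-B\|\lesssim\epsilon,\qquad\|g_\zeta\|_{V'}\lesssim1\qquad\text{for all }\zeta\in\mathcal Z.$$
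Both families are holomorphic in $\zeta$.

By (3), $B$ has a bounded left inverse $B^+$. For small $\epsilon$, the function
$$W_\zeta=(B^+B_\zeta)^{-1}B^+g_\zeta$$
is holomorphic on $\mathcal Z$ and satisfies $\|W_\zeta\|_0\lesssim1$. By (17), it equals $e^{-\gamma}U\circ\Phi$ for small real $\zeta$. On $D^tO_{d-1}$, all the cutoffs equal one. Hence $Y_\zeta=e^{\sigma_1+\dots+\sigma_{d-1}}W_\zeta\circ D^t$ has the stated properties. ∎

### 4.2. Proof of Theorem 4

It remains to control the direction normal to $F_{d-1}$. Choose Cartesian coordinates in which this is the last direction, and write $B(W,\phi)=\sum_{i=0}^d(\mathcal A^iW,\partial_i\phi)$, with a corresponding splitting of $g$. In the interior of $F_d$, equation (2) reads
$$\sum_{i=1}^d\partial_i(\mathcal A^iU-g^i)=\mathcal A^0U-g^0. \tag{18}$$

We claim that $|\mathcal A^d(x)v|\gtrsim|v|$ for all $x\in F_d$ and all vectors $v$. Apply (3) to $W=\psi(x)e^{\mathrm ikx_d}v$, where $\psi$ is smooth and supported in the interior of $F_d$, and let $k\to\infty$. After integration by parts in the tangential variables, the terms with $i\ne d$ tend to zero uniformly for $\|\phi\|_1\le1$, by Rellich's theorem. Thus $\|\psi v\|_0\lesssim\|\psi\mathcal A^dv\|_0$, which proves the claim.

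Let $Y=Y_{(\sigma,0)}$. Let $O$ be a fixed neighborhood in $F_d$ of $[a_{d-1},a_d]$, contained in the relative interior of $O_{d-1}$. For small real $\sigma$, the function $Y$ satisfies the pullback of (18) under $D^{t+\sigma}$. By the identity theorem, it does so whenever $(\sigma,0)\in\mathcal Z$.

The map $D^{t+\sigma}$ has bounded gradient, and by (16) it takes $O$ to within $C\epsilon$ of $F_d$. Hence $S=\mathcal A^d\circ D^{t+\sigma}$ has the bounded holomorphic left inverse $(S^TS)^{-1}S^T$ on a fixed complex neighborhood of $O$. Multiplying the equation by it gives
$$\partial_dY=\sum_{i=1}^{d-1}E_i\partial_iY+E_0Y+e, \tag{19}$$
where $E_i$ and $e$ are holomorphic and uniformly bounded on a fixed complex neighborhood of $O$.

The identity theorem also shows that the tangential derivatives of $Y$ are the $z$-derivatives of $Y_{(\sigma,z)}$ at $z=0$. Cauchy's estimates give
$$\|\partial^\alpha Y\|_{0,O}\le M_t\,C^{|\alpha|}\alpha!\qquad\text{whenever }\alpha_d=0.$$
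By (19), a bound of the same form holds for $\partial_d\partial^\alpha Y$, and $Y$ is smooth. By Sobolev embedding, near each point of the open segment the restriction of $Y$ to the hyperplane $\{y_d=\text{const}\}$ is analytic, with a fixed radius and a bound $\lesssim M_t$.

Take this restriction as Cauchy data for (19). The linear Cauchy–Kovalevskaya theorem gives a holomorphic solution on a complex ball about that point. The radius depends only on the radii of holomorphy and on the bounds for the $E_i$, and the solution is bounded by $CM_t$. By Holmgren's theorem, it agrees with $Y$ near the point. (See [11] for both theorems.)

The bound $|\partial^\alpha Y|\lesssim M_tC^{|\alpha|}\alpha!$ therefore holds for every $\alpha$ along the open segment. The map $\sigma\mapsto Y_{(\sigma,0)}$ is holomorphic in $L^2$ and locally bounded in every Sobolev norm, so these derivatives are holomorphic in $\sigma$. For small real $\sigma$,
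$$U\circ\varphi_\kappa(t_1+\sigma_1,\dots,t_{d-1}+\sigma_{d-1},t_d)=Y_{(\sigma,0)}\big(a_{d-1}+t_d(a_d-a_{d-1})\big).$$
Cauchy's estimates on the discs $|\sigma_j|<\epsilon(1+t_j)$ complete the proof. ∎

## 5. Bit complexity

Choose $L\approx b$ with $e^{-\beta L}\le2^{-2b}$. Then choose $N\approx b$ with $N\ge C_0L$, so large that cellwise analytic functions with bound $O(1)$ are interpolated within $2^{-2b}$. Thus $n\approx b^d\log^{d-1}b$.

The eigenvalues of $\mathbf M$ and $\mathbf G$ lie in $[N^{-C},N^C]$. By Theorem 2, so do the singular values of $\mathbf B$. This is the purpose of the scaling (5) and of the truncated weights: every step of the iteration needs only $O(\log N)$ guard bits.

We use three known algorithms. In the first two, the inputs are bounded by $2^k$ and the permitted error is $2^{-k}$.

- **(A1)** Fourier and cosine transforms and convolutions of length $O(N)$ cost $\tilde O(Nk)$ bit operations. This is due to Schönhage; see [18, Section 1 and Theorem 3].
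- **(A2)** For a polynomial of degree $O(N)$, evaluation at $O(N)$ points of $[-1,1]$ and a Taylor shift by a constant each cost $\tilde O(N(N+k))$ bit operations [18, Theorem 9 and Section 3.2].
- **(A3)** A symmetric diagonally dominant system with $O(n)$ nonzero entries of $O(\log n)$ bits can be solved with relative energy error $n^{-C}$, with probability at least $1/2$, in $\tilde O(n)$ bit operations [14].

When (A3) is applied to $\mathbf G$, we compute the residual and repeat the solve if the residual is too large. Randomness then affects only the running time.

### 5.1. Matrix-free operators

Let $\mathbf g$ be the load vector of (2) on $V_0$.

**Lemma 4.** *In $\tilde O(b^{d+1})$ bit operations one can compute a vector $\hat{\mathbf g}$ and a representation of a matrix $\hat{\mathbf B}$ such that*
$$\|\hat{\mathbf B}-\mathbf B\|+|\hat{\mathbf g}-\mathbf g|\le N^C2^{-2b}.$$
*For $1\le k\le3b$, each of $\hat{\mathbf B}$, $\hat{\mathbf B}^T$, and $\mathbf M^{-1}$ can then be applied to a vector of norm $N^{O(1)}$, with error $2^{-k}$, in $\tilde O(nk)$ bit operations.*

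*Proof.* *Setup.* On each $\kappa$, rewrite the input polynomials in the affine coordinates $\rho_j$. This takes a fixed number of permutations, scalings, translations, and shears. A translation or shear consists of $O(b^{d-1})$ univariate Taylor shifts, and $O(b)$ bits of precision suffice. By (A2), the cost is $\tilde O(b^{d+1})$.

Substituting $\rho_j=s_1\cdots s_j$ only relabels the monomials. Evaluate the resulting polynomials, one variable at a time, on the tensor grid of the Chebyshev points of all cells of $Q_{2L}$. This takes $\tilde O(b^{d-1})$ applications of (A2). Cosine transforms then give the interpolants in $\mathcal Q_{N-1}$ of $w_iA_i$ and $w_ig_i$, which approximate these functions within $N^C2^{-2b}$. Inserting the interpolants in (9) defines $\hat{\mathbf B}$ and $\hat{\mathbf g}$.

*Applying $\hat{\mathbf B}$.* On each cell, multiply $q_\kappa$ by the interpolated coefficients, using cosine transforms. The product must then be integrated, in each variable, against $\psi_\nu$ or $\psi_\nu'$. By integration by parts, these integrals are combinations of $O(1)$ values of the first two antiderivatives at the grid points. The antiderivatives are given by the Chebyshev recurrence, and their values by one more cosine transform.

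There are $O(1)$ stages, each of norm $N^{O(1)}$. It therefore suffices to read and compute with $k+O(\log N)$ bits, and (A1) gives the stated cost. The transposed stages apply $\hat{\mathbf B}^T$, and the same integration gives $\hat{\mathbf g}$.

*Applying $\mathbf M^{-1}$.* Each block of $\mathbf M$ is a multiple of a tensor power of $\mathbf M_1$, the $L^2(-1,1)$ Gram matrix of $T_0,\dots,T_{N-1}$. With $\mathcal L_N$ the Legendre polynomial, the Christoffel–Darboux formula reads
$$\mathcal K(x,y):=\sum_{j,l}(\mathbf M_1^{-1})_{jl}T_j(x)T_l(y)=\frac N2\,\frac{\mathcal L_N(x)\mathcal L_{N-1}(y)-\mathcal L_{N-1}(x)\mathcal L_N(y)}{x-y}.$$
Given $\mathbf m$, a cosine transform yields weights $v_\nu$ at the $N$ Chebyshev–Gauss points $y_\nu$ such that $m_l=\sum_\nu v_\nu T_l(y_\nu)$. Then $\mathbf M_1^{-1}\mathbf m$ is the coefficient vector of $\sum_\nu v_\nu\mathcal K(\cdot,y_\nu)$.

We evaluate this polynomial at the $N+1$ Chebyshev–Lobatto points and transform back. The evaluation consists of diagonal scalings and convolutions with polynomially bounded entries, because
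$$\frac1{\cos\theta-\cos\vartheta}=\frac1{2\sin\vartheta}\Big(\cot\frac{\vartheta-\theta}2+\cot\frac{\vartheta+\theta}2\Big).$$
The Legendre values are computed during setup by (A2). ∎

For large $b$, Theorem 2 remains valid with $\hat{\mathbf B}$ in place of $\mathbf B$.

### 5.2. Recursion on the precision

A preconditioned iteration at full precision would take $O(b)$ steps, each of cost $\tilde O(nb)$. To save a factor of $b$, most steps are performed at low precision. Let
$$\hat{\mathbf B}^+=(\hat{\mathbf B}^T\mathbf G^{-1}\hat{\mathbf B})^{-1}\hat{\mathbf B}^T\mathbf G^{-1},$$
and fix $\eta=N^{-C}$ such that $\eta\|\hat{\mathbf B}^+\|\le1/2$.

**Lemma 5.** *Let $1\le k\le2b$. Suppose that $\mathbf r$ is given with $k+O(\log N)$ bits per entry, and that*
$$|\mathbf r-\hat{\mathbf B}\mathbf e|\le2^{-k}\eta/k$$
*for some unknown $\mathbf e$ with $|\mathbf e|\le1$. Then a vector $\mathbf x$ with $|\mathbf x-\mathbf e|\le2^{-k}$ can be computed in $\tilde O(nk)$ expected bit operations.*

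*Proof.* For $k=1$, we have $|\hat{\mathbf B}^+\mathbf r-\mathbf e|\le1/4$. By Theorem 2, for a small fixed $\theta$, the iteration
$$\mathbf x\leftarrow\mathbf x+\theta\,\mathbf M^{-1}\hat{\mathbf B}^T\mathbf G^{-1}(\mathbf r-\hat{\mathbf B}\mathbf x)$$
contracts toward $\hat{\mathbf B}^+\mathbf r$ by a fixed factor in the $\mathbf M$-norm. Starting from zero, $O(\log N)$ steps, each with error $N^{-C'}$ for a large constant $C'$, approximate this limit within $1/4$. By Lemma 4 and (A3), the cost is $\tilde O(n)$.

For $k\ge2$, let $k_1=\lfloor k/2\rfloor$ and $k_2=\lceil k/2\rceil$. A recursive call with parameter $k_1$ gives $\mathbf x_1$ with $|\mathbf x_1-\mathbf e|\le2^{-k_1}$. Put
$$\mathbf r'=2^{k_1}(\mathbf r-\hat{\mathbf B}\mathbf x_1),\qquad\mathbf e'=2^{k_1}(\mathbf e-\mathbf x_1).$$
Then $|\mathbf e'|\le1$ and $|\mathbf r'-\hat{\mathbf B}\mathbf e'|\le2^{-k_2}\eta/k$. A second call, with parameter $k_2$, gives $\mathbf x_2$. We return $\mathbf x_1+2^{-k_1}\mathbf x_2$.

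Since $k_i\le2k/3$, the input to call $i$ may carry an additional error $2^{-k_i}\eta/(2k)$. This permits rounding it to $k_i+O(\log N)$ bits, and computing $\mathbf r'$ at cost $\tilde O(nk)$ by Lemma 4. The recursion has $O(\log k)$ levels, and each costs $\tilde O(nk)$ in total. ∎

### 5.3. Proof of Theorem 1

**Claim (i).** Let $\mathbf x^*$ be the coefficient vector of the best approximation of $U$ in $X_N$. By (2), Theorem 3, and Lemma 4,
$$|\mathbf x^*|\le N^C,\qquad|\hat{\mathbf g}-\hat{\mathbf B}\mathbf x^*|\le N^C2^{-2b}.$$
Divide $\mathbf x^*$ and $\hat{\mathbf g}$ by a power of two of size $N^{O(1)}$, so that the first has norm at most one, and round the second. For large $b$, Lemma 5 applies with $k=\lceil3b/2\rceil$. After rescaling, its output represents a function $W\in X_N$ with
$$\|U-W\|_0\lesssim2^{-2b}+N^C2^{-3b/2}.$$
For large $b$, the error is therefore at most $2^{-b}$. The total expected cost is $\tilde O(b^{d+1}+nb)=\tilde O(b^{d+1})$.

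**Claim (ii).** Fix $T\in\mathcal T$, and let $\psi_T$ be the product of its barycentric coordinates. Let $\mathcal F\subset\mathcal H$ consist of the functions with one fixed component equal to $\psi_Tq$ on $T$, where $q$ has total degree at most $k$. They vanish outside $T$ and in all other components.

Each $u\in\mathcal F$ solves (1) with $f=A\,\mathcal Eu$. By the Nikolskii and Bernstein–Walsh inequalities, the polynomial $\mathcal Eu$ is bounded by $C^{k+1}\|\mathcal Eu\|_0$ on the complex $R$-neighborhood of $T$. Take $k=\lfloor cb\rfloor$ with $c$ small. Then $f$ is admissible whenever $\|\mathcal Eu\|_0\le2^{-b/2}$.

The set of solutions thus contains a Euclidean ball of radius $2^{-b/2}$ and dimension $m=\binom{k+d}{d}\approx b^d$. By comparison of volumes, covering this ball with balls of radius $2^{-b}$ requires at least $2^{mb/2}$ of them. Finally, any space of dimension less than $m$ is orthogonal to some point on the boundary of this ball, and so has distance $2^{-b/2}>2^{-b}$ from that point. ∎

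## 6. Conclusions

Up to logarithmic factors, a well-posed problem (1) with piecewise analytic data on a polytope can be solved in the time needed to write down its solution. The Duffy transformation, taken in logarithmic coordinates, reduces the number of unknowns to nearly that of a problem without singularities. A low-order-refined test space reduces preconditioning to a single diagonally dominant matrix, for all form degrees and in every dimension.

The result is asymptotic in the accuracy. Its constants depend on the mesh and on the stability constant of the problem, and hence on the frequency in wave problems. We have not tracked these constants or tested the method numerically. The computed approximation of $(u,\mathrm du)$ is discontinuous, and randomization enters only through the graph solver. Conforming and deterministic versions of the same complexity are left for future work.

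## References

1. J. Aguilar and J.-M. Combes. A class of analytic perturbations for one-body Schrödinger Hamiltonians. *Comm. Math. Phys.* 22 (1971).
2. E. G. Boman, B. Hendrickson, and S. Vavasis. Solving elliptic finite element systems in near-linear time with support preconditioners. *SIAM J. Numer. Anal.* 46 (2008).
3. J. H. Bramble, T. V. Kolev, and J. E. Pasciak. The approximation of the Maxwell eigenvalue problem using a least-squares method. *Math. Comp.* 74 (2005).
4. J. H. Bramble and J. E. Pasciak. A new approximation technique for div-curl systems. *Math. Comp.* 73 (2004).
5. C. Canuto, P. Gervasio, and A. Quarteroni. Finite-element preconditioning of G-NI spectral methods. *SIAM J. Sci. Comput.* 31 (2010).
6. N. Chalmers and T. Warburton. Low-order preconditioning of high-order triangular finite elements. *SIAM J. Sci. Comput.* 40 (2018).
7. M. Costabel, M. Dauge, and S. Nicaise. Analytic regularity for linear elliptic systems in polygons and polyhedra. *Math. Models Methods Appl. Sci.* 22 (2012).
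8. K. Gröger. A $W^{1,p}$-estimate for solutions to mixed boundary value problems for second order elliptic differential equations. *Math. Ann.* 283 (1989).
9. B. Guo and I. Babuška. The h-p version of the finite element method. *Comput. Mech.* 1 (1986).
10. R. Haller-Dintelmann, A. Jonsson, D. Knees, and J. Rehberg. Elliptic and parabolic regularity for second order divergence operators with mixed boundary conditions. arXiv:1310.3679.
11. L. Hörmander. *The Analysis of Linear Partial Differential Operators I*. Springer, 1983. Sections 8.6 and 9.4.
12. W. Hunziker. Distortion analyticity and molecular resonance curves. *Ann. Inst. H. Poincaré Phys. Théor.* 45 (1986).
13. A. Husain. $h$-$p$ spectral element methods for three dimensional elliptic problems on non-smooth domains using parallel computers. arXiv:1110.2316.
14. J. A. Kelner, L. Orecchia, A. Sidford, and Z. A. Zhu. A simple, combinatorial algorithm for solving SDD systems in nearly-linear time. arXiv:1301.6628.
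15. P. Khurana, H. Wüstenberg, D. Moxey, A. Chatzopoulos, J. Hoessler, and S. J. Sherwin. Low-order refined preconditioning for spectral/hp element method for complex, 3D geometries. arXiv:2609.31443.
16. A. Kiełbasiński. Iterative refinement for linear systems in variable-precision arithmetic. *BIT* 21 (1981).
17. K. Knook, S. Olver, and I. P. A. Papadopoulos. Quasi-optimal complexity $hp$-FEM for the Poisson equation on a rectangle. arXiv:2402.11299.
18. A. Kobel and M. Sagraloff. Fast approximate polynomial multipoint evaluation and applications. arXiv:1304.8069.
19. Y. Nakatsukasa and L. N. Trefethen. Reciprocal-log approximation and planar PDE solvers. arXiv:2010.01807.
20. S. A. Orszag. Spectral methods for problems in complex geometries. *J. Comput. Phys.* 37 (1980).
21. D. Pauly and M. Schomburg. Hilbert complexes with mixed boundary conditions, Part 1: de Rham complex. arXiv:2106.03448.
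22. W. Pazner. The high-order finite element Duffy de Rham complex and low-order-refined preconditioning. arXiv:2604.00148.
23. W. Pazner, T. Kolev, and C. R. Dohrmann. Low-order preconditioning for the high-order finite element de Rham complex. *SIAM J. Sci. Comput.* 45 (2023).
24. D. Schötzau and C. Schwab. Exponential convergence of hp-FEM for elliptic problems in polyhedra: mixed boundary conditions and anisotropic polynomial degrees. *Found. Comput. Math.* 18 (2018).
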